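\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\VV}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\MM}{\mathfrak M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\newcommand{\step}[2]{\par\smallskip\noindent{\bf Step #1:} {\it #2}\par\noindent}

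\begin{document}

\title{On the boundedness of minimal models up to deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that minimal klt pairs of dimension $n$, Kodaira dimension at least $n-2$ and fixed Iitaka volume are bounded up to locally trivial analytic deformation. In particular, they have finitely many topological types. No multisection or polarization is prescribed. For arbitrary positive Kodaira dimension, we obtain a version in codimension one from conditions on the general fiber and its monodromy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over the complex numbers.

The Minimal Model Program reduces the classification of varieties of non-negative Kodaira dimension to that of \emph{good minimal models}, that is, projective klt pairs $(X,\Delta)$ with $K_X+\Delta$ semi-ample. Such a pair has an Iitaka fibration $f\colon X\to Y$, and $K_X+\Delta\sim_\Q f^*L$ with $L$ ample. We write $\kappa=\dim Y$, and we always assume $\kappa\geq 1$. The number $L^\kappa$ is the \emph{Iitaka volume}. For a hyperstandard set of coefficients $\Phi$ (see \S\ref{conventions}), let $\MM(n,v,\Phi)$ be the set of good minimal models of dimension $n$ with Iitaka volume $v$ and coefficients in $\Phi$.

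The members of $\MM(n,v,\Phi)$ with $\kappa=n$ are bounded \cite{HMX18,MST}, so the volume determines the topology up to finitely many choices. Filipazzi asked what can be said about $X$ when $\kappa<n$, if both the base and the general fiber of $f$ are bounded \cite{Fil}. For $\kappa=n-1$, he proved boundedness in codimension one when $f$ has a multisection of fixed degree. Filipazzi, Hacon and Svaldi improved this to boundedness for threefolds \cite{FHS}. Fibers of higher dimension are treated by Jiao \cite{Jiao}, by Jiang, Jiao and M.~Zhu \cite{JJZ}, and by H.~Zhu \cite{Zhu}. These results assume that the total space carries a multisection, or a relative polarization, of bounded degree. Without such an assumption, boundedness fails already for surfaces \cite[\S 3]{Fil}.

For surfaces, however, the failure is only algebraic. By Kodaira's theory, minimal elliptic surfaces with a given Iitaka volume form finitely many families, once non-algebraic members are allowed \cite{Kod,FM}. We show that the same is true in higher dimension.

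We say that a set of pairs is \emph{bounded up to deformation} if there is a bounded set $\mathfrak B$ such that each of the pairs is joined to a member of $\mathfrak B$ by a finite chain of locally trivial complex analytic deformations. We define \emph{bounded in codimension one up to deformation} in the same way.

\begin{theorem}\label{main}
Fix $n$, $v$ and $\Phi$. The pairs in $\MM(n,v,\Phi)$ with $\kappa\geq n-2$ are bounded up to deformation. In particular, $(X,\Supp\Delta)$ has only finitely many homeomorphism types, and the smooth $X$ among them form finitely many deformation classes of complex manifolds.
\end{theorem}

\begin{remark}
A minimal klt pair with $\kappa\geq n-2$ is good, by \cite[Theorem 1.5]{Fil} and \cite[Proposition 2.4]{Lai}. Thus, Theorem \ref{main} covers all minimal threefolds of positive Kodaira dimension. It fails if the Iitaka volume is only bounded above; see Example \ref{ex3}.
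\end{remark}

As a consequence, we obtain a higher-dimensional counterpart of the finiteness theorem of Friedman and Morgan for complex structures on a four-manifold \cite{FM}.

\begin{corollary}\label{topology}
Fix $n\geq 3$, a graded ring $R$, and $c\in R^2$ with $c^{n-2}$ not torsion. The smooth projective $n$-folds $X$ with $K_X$ semi-ample and $(H^*(X,\Z),[K_X])\cong(R,c)$ form finitely many deformation classes.
\end{corollary}

If $\kappa\leq n-3$, some hypothesis on the fibers is needed at present. Indeed, the analog of Theorem \ref{main} for products would contain the finiteness problem for Calabi--Yau threefolds. We prove the following.

\begin{theorem}\label{general}
Fix $n$, $v$, $\Phi$, a number $w$, and a compact K\"ahler manifold $F_0$ with torsion canonical bundle. Assume that each strict Calabi--Yau factor of dimension at least $3$ in the Beauville--Bogomolov decomposition of $F_0$ has $b_2=1$. Consider the pairs in $\MM(n,v,\Phi)$ whose very general fiber $(F,\Delta_F)$ satisfies one of the following conditions:
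\begin{enumerate}
\item $F$ has a big line bundle of volume at most $w$ whose numerical class is invariant under monodromy; or
\item $\Delta_F=0$, and $F$ is smooth and deformation equivalent to $F_0$ through K\"ahler manifolds.
\end{enumerate}
These pairs are bounded in codimension one up to deformation. In particular, they have finitely many fundamental groups, and the smooth ones with $\Delta=0$ have bounded Betti numbers.
\end{theorem}

\begin{remark}
Condition (1) allows arbitrary klt Calabi--Yau fibers, and no bounded multiple of the class is required to come from $X$. Condition (2) involves no polarization. It includes abelian varieties, hyperk\"ahler manifolds of any fixed deformation type, and \'etale quotients of their products. We do not remove the words ``in codimension one'' from Theorem \ref{general}. In Theorem \ref{main}, we do so by using the cone conjecture in relative dimension two \cite{MS}.
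\end{remark}

There are two obstructions to finding a divisor of bounded relative degree, and we remove each by an explicit deformation. The first is the class of the Albanese torsor of the generic fiber. We reduce its order by a Tate--Shafarevich twist (Theorem \ref{albanese}). The difficulty is to twist $X$ along all of its singular fibers, over a singular base. We do so by means of an $L^2$ estimate for vertical vector fields, which needs no description of these fibers. The second obstruction comes from the holomorphic $2$-forms on $F$ that are invariant under monodromy. We show that they force a quasi-\'etale cover of $X$ to be the product of a hyperk\"ahler manifold and an abelian scheme (Theorem \ref{splitting}). Both factors can then be deformed. After these two operations, \cite{JJZ} applies.

Several of the tools have a history. Twisting goes back to Kodaira \cite{Kod}, and its use for boundedness to Dolgachev and Gross \cite{DG,Gro}. Analytic families of twists appear in \cite{CHL,AR}. The closest earlier result is due to Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS}, who prove that Lagrangian fibered symplectic varieties have finitely many deformation types. From them we take the use of Zarhin's trick to control local systems, and the plan of interpolating algebraic twists by analytic ones. The deformations of abelian schemes that we use are those studied by Faltings \cite{Fal}. The embedding of transcendental lattices in a fixed unimodular lattice follows \cite{OS}. Small locally trivial deformations of minimal models over their base are used for the Kodaira problem in \cite{Approx}.

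\section{Preliminaries}

\subsection{Conventions}\label{conventions}
We fix a finite set $\mathcal R\subset\Q\cap[0,1]$ containing $0$ and $1$, and we set $\Phi=\{1-r/m\mid r\in\mathcal R,\ m\geq1\}$. We abbreviate $\MM(n,v,\Phi)$ to $\MM$. A quantity is \emph{bounded} if it is bounded on the set of pairs under consideration. We write $a(E;X,\Delta)$ for the log discrepancy.

For $(X,\Delta)\in\MM$, set $K=\CC(Y)$. Let $X_\eta$ be the generic fiber of $f$, and let $(F,\Delta_F)$ be a very general fiber. The symbol $Y'$ denotes a dense Zariski open subset of $Y$, which we shrink as needed, and $X'=f^{-1}(Y')$. We let $\hat X$ be a functorial log resolution of $(X,\Delta)$, with induced morphism $\hat f\colon\hat X\to Y$ and fiber $\hat F$.

An \emph{invariant class} is the numerical class of a line bundle on $F$ that is fixed by monodromy. Equivalently, it is a Galois invariant numerical class on the geometric generic fiber. An \emph{invariant $2$-form} is a holomorphic $2$-form on $\hat F$ whose cohomology class is fixed by monodromy. We freely use Deligne's semisimplicity theorem and his theorem of the fixed part \cite{Del}.

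\subsection{Canonical bundle formula}\label{cbf}
Write $L\sim_\Q K_Y+B_Y+\mathbf M_Y$ for the canonical bundle formula. We call a subset of $\MM$ \emph{tame} if two numbers are bounded on it: the torsion index of $K_F+\Delta_F$, and the middle Betti number of some smooth projective model of the associated cyclic cover of $F$. This depends only on the crepant birational classes of the fibers.

\begin{lemma}\label{base}
For a tame set, there are $\epsilon>0$ and $r$ such that every member satisfies the following. Both $(Y,B_Y,\mathbf M)$ and $(X,\Delta)$ are $\epsilon$-log canonical. There is a very ample divisor $H$ on $Y$ for which $Y$, $\Supp B_Y$ and $\mathbf M_Y$ have degree at most $r$. In particular, the coefficients of $\Delta$ lie in a finite set.
\end{lemma}

\begin{proof}
The coefficients of $B_Y$ lie in a DCC set by \cite{HMX14}, and a bounded multiple of $\mathbf M$ is b-Cartier by \cite[Theorem 5.1]{Flo}. Generalized klt pairs of this kind, with ample log canonical class of fixed volume, are bounded, and their log discrepancies in $(0,1]$ take finitely many values \cite[Theorems 1.3 and 1.4]{Bir21}. This gives $H$ with $H^\kappa$ and $L\cdot H^{\kappa-1}$ bounded, and it gives $\epsilon$ on the base. By adjunction, $-K_Y\cdot H^{\kappa-1}\leq 2+(\kappa-1)H^\kappa$. As $B_Y$ and $\mathbf M_Y$ have non-negative degree, their degrees are bounded.

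A vertical divisor over $X$ has log discrepancy at least $\epsilon$, by the definition of the boundary b-divisor. The horizontal ones are controlled by global ACC \cite[Lemma 2.48]{Bir19}.
\end{proof}

For a klt Calabi--Yau fibration over a curve, call the degree of the moduli part the \emph{Hodge degree}. It is non-negative and scales with the degree under base change. It does not change when the fibers are replaced by finite \'etale covers \cite[Proposition 3.1]{Amb}. It is additive under fiber products by the K\"unneth formula, since after a base change the moduli part is the canonical extension of a top Hodge bundle \cite[\S 8.4]{Kol07}.

Let $C\subset Y$ be a general complete intersection curve of members of $|H|$. We conclude that, for a tame set, \emph{each direct factor of a finite \'etale cover of the fibers has Hodge degree at most $er$ on a cover of $C$ of degree $e$}.

\subsection{Boundedness}
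A set of pairs is \emph{bounded} if the couples $(X,\Supp\Delta)$ are fibers of one projective family over a scheme of finite type. A subset of $\MM$ is \emph{bounded in codimension one} if each member is isomorphic in codimension one, as a pair, to a member of a fixed bounded subset of $\MM$.

A \emph{locally trivial deformation} is a proper holomorphic family of pairs over a connected complex manifold that is a product locally on the total space. Its fibers need not be algebraic. They are all homeomorphic, as one sees by patching local lifts of vector fields with a partition of unity. A bounded set has finitely many homeomorphism types by \cite{Ver}.

We will use the following two theorems.

\begin{theorem}[{\cite[Corollary 1.8]{JJZ}; see also \cite[Theorem 3.6]{Zhu}}]\label{JJZ}
Fix $w$. The pairs in $\MM$ that have an $f$-ample $\Q$-Cartier integral divisor $N$ with $\vol(N|_F)\leq w$ are bounded in codimension one.
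\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{MS}}]\label{MS}
Let $(\cX,\mathcal B)\to\cY$ be a contraction of relative dimension at most $2$ from a $\Q$-factorial klt pair with $K_{\cX}+\mathcal B\sim_{\Q,\cY}0$. Its movable effective cone has finitely many Mori chambers and faces modulo pseudo-automorphisms of the pair over $\cY$. In particular, the targets of its birational contractions over $\cY$ form finitely many isomorphism classes of pairs over $\cY$.
\end{theorem}

\subsection{The Albanese torsor}\label{albsetup}
Let $A=\Aut^0(X_\eta,\Delta_\eta)$. Let $X_\eta\to J^1$ be the universal morphism to a torsor under an abelian variety $J$ over $K$. The \emph{Albanese order} of $(X,\Delta)$ is the order of $[J^1]\in H^1(K,J)$. It is a birational invariant of $f$.

By \cite{Amb,Xu}, $A$ is an abelian variety and $A\to J$ is an isogeny. Moreover, the geometric generic fiber has a finite \'etale cover that is the product of $A$ with another pair. Twisting $X_\eta$ by a class in $H^1(K,A)$ adds the image of this class to $[J^1]$. It changes neither the geometric generic fiber nor the monodromy on its cohomology.

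We spread out $A$ and $J$ over $Y'$, and we let $\VV$ be the local system with fibers $H_1(J_y,\Z)$. Thus, $\VV_\Q$ has fibers $H_1(A_y,\Q)$, and its dual is $R^1\hat f_*\Q|_{Y'}$.

\subsection{Technical statements}

\begin{lemma}\label{fibers}
Fix $w$. The pairs in $\MM$ whose fiber $F$ has a big line bundle of volume at most $w$ form a tame set. On this set, the kernel of the pull-back $\Pic^\tau(F)\to\Pic^0(A)$ by an orbit map has bounded order. Furthermore, there is a bounded $k$ such that $1\leq h^0(F,\cN^k)\leq k^d\vol(\cN)+d$ for every big line bundle $\cN$ on $F$, where $d=\dim F$.
\end{lemma}

\begin{proof}
The ample model of the given line bundle is crepant birational to $(F,\Delta_F)$. It is a klt Calabi--Yau pair with an ample integral divisor of volume at most $w$. So it is bounded \cite[Corollary 1.6]{Bir23}, with finitely many coefficients by \cite{HMX14}. The order of the kernel is the index of $H_1(A,\Z)$ in $H_1(F,\Z)$, which is the same for the ample model \cite{Tak}. The first two claims follow by Noetherian induction.

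By \cite[Corollary 1.4]{Bir23}, applied to the ample model of $\cN$, the system $|\cN^k|$ is birational for a bounded $k$. The last claim follows from the lower bound for the degree of a non-degenerate projective variety.
\end{proof}

\begin{lemma}\label{families}
Let $\mathfrak B\subset\MM$ be bounded.
\begin{enumerate}
\item The Iitaka fibrations of its members occur as fibers of finitely many projective families of Iitaka fibrations $(\cX,\mathcal B)\to\cY\to T$, with $(\cX,\mathcal B)$ klt and $K_{\cX}+\mathcal B\sim_{\Q,\cY}0$.
\item The pairs in $\MM$ with a crepant birational contraction to a member of $\mathfrak B$ are bounded in codimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas \ref{fibers} and \ref{base}, the pairs are $\epsilon$-log canonical with finitely many coefficients. Then (1) follows from \cite[Proposition 2.4]{HX} and the theory of minimal models in families \cite{HMX18}, as in the proof of \cite[Theorem 6.1]{Fil}.

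For (2), we may shrink $T$ and pass to \'etale covers. Choose a log resolution that is log smooth over $T$, on which the crepant pull-back is terminal, and whose exceptional divisors have irreducible fibers. Every exceptional divisor over a fiber with log discrepancy at most $1$ is the restriction of one of these. We extract each possible subset by \cite[Corollary 1.4.3]{BCHM}, and we conclude by Noetherian induction.
\end{proof}

\begin{lemma}\label{transcendental}
Let $(X,\Delta)$ be a good minimal model. Let $\Theta\subset H^2(\hat X,\Q)$ be a Hodge substructure without non-zero Hodge classes. If $\Theta$ restricts to zero on $\hat F$, then it restricts to zero on every fiber of $\hat f$.
\end{lemma}

\begin{proof}
The sheaves $R^i\hat f_*\cO_{\hat X}=R^if_*\cO_X$ are torsion free \cite[Corollary 10.15]{Kol95}. Hence, $\Theta_\CC$ maps to zero in $H^0(Y,R^2\hat f_*\cO_{\hat X})$, and so in $H^2(Z,\cO_Z)$ for every reduced fiber $Z$. The projection $H^2(Z,\CC)\to\mathrm{Gr}^0_FH^2(Z,\CC)$ factors through $H^2(Z,\cO_Z)$. Therefore, the image of $\Theta$ in $H^2(Z,\Q)$, which is pure of weight $2$, has type $(1,1)$. As $\Theta$ is semisimple and has no Hodge classes, this image is zero.
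\end{proof}

\begin{lemma}\label{curves}
Let $\Gamma\backslash\mathbb D$ be a locally symmetric variety, with $\Gamma$ arithmetic and torsion free. Consider the morphisms to it from smooth connected curves that have bounded degree with respect to a polarization of the Baily--Borel compactification. The images of the fundamental groups of these curves form finitely many conjugacy classes of subgroups of $\Gamma$.
\end{lemma}

\begin{proof}
We may ignore constant maps. The image curves have bounded degree. By \cite{Ver}, their normalizations yield finitely many conjugacy classes of finitely generated subgroups. Each morphism has bounded degree onto its image, so it yields a subgroup of bounded index in one of these.
\end{proof}

\section{Examples}

The first two examples show the two deformations that we will use.

\begin{example}
Let $C$ be a curve of genus at least $2$, and let $E$ be an elliptic curve. A class $c\in H^1(C,H_1(E,\Q))$ defines a flat $E$-bundle $X_c\to C$, which is projective. These surfaces include the unbounded set in \cite[Example 3.1]{Fil}. Since $H_1(E,\R)=\operatorname{Lie}E$, the bundle $X_{tc}$ makes sense for all $t\in\CC$. This family joins $X_c$ to $E\times C$.
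\end{example}

\begin{example}
The threefolds $S\times C$, with $S$ a projective K3 surface, have fixed Iitaka volume and are not bounded. They have no vertical vector fields. To reach a bounded set, the fiber itself has to move.
\end{example}

\begin{example}\label{ex3}
Consider projective elliptic surfaces over a curve of genus $2$, with $\chi(\cO)=1$ and exactly two multiple fibers, both of multiplicity $m$. The Iitaka volume is $5-2/m$, and the torsion of $H_1$ is $\Z/m$ \cite{FM}. So an upper bound on the Iitaka volume does not bound the topology.
\end{example}

\section{Tate--Shafarevich twists}

We keep the notation of \S\ref{albsetup}. Fix a K\"ahler form $\omega$ on $\hat X$ with integral class. For $y\in Y'$, the group $A_y$ acts on $\hat X_y$. The pull-back of $[\omega]$ by an orbit map is a polarization $\psi$ of $A_y$, which gives an isomorphism
\[
\psi\colon\VV_\Q\xrightarrow{\ \sim\ }R^1\hat f_*\Q|_{Y'}.
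\]
Since $H_1(A_y,\R)=\operatorname{Lie}A_y$, a local section $\lambda$ of $\VV_\Q$ defines a vertical holomorphic vector field $\xi_\lambda$ on $X'$.

\begin{proposition}\label{fields}
Let $U\subset Y$ be open in the Euclidean topology, let $u\in H^0(U,R^1\hat f_*\Q)$, and set $\lambda=\psi^{-1}(u|_{U\cap Y'})$. Then $\xi_\lambda$ extends to a holomorphic vector field on $X_U$. Its flow is defined for all complex times. It preserves $f$, $\Delta$, and a given isomorphism $\cO_X(m(K_X+\Delta))\cong f^*\cO_Y(mL)$.
\end{proposition}

\begin{proof}
The claim is local on $U$. So we may represent $u$ by a smooth closed real $1$-form on $\hat X_U$ with $|u|_\omega\leq M$. We may also assume that $\cO_Y(mL)$ has a generator on $U$. Let $s$ be the corresponding meromorphic $m$-canonical form, and let $\mu=|s|^{2/m}$. As the pair is klt, we may assume that $\mu(X_U)$ is finite. As $\Delta\geq0$, the measure $\mu$ dominates a smooth volume form locally on the smooth locus of $X_U$.

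The proper connected group $A_y$ acts trivially on the log pluricanonical forms of $X_y$. Hence, over $Y'$, the measure $\mu$ disintegrates into $A_y$-invariant measures $\mu_y$ on the fibers. Regard $\xi=\xi_\lambda$ as a real vector field, and let $I$ be the complex structure. The average of $\omega(\xi,I\xi)$ over any orbit of $A_y$ is $\psi(\lambda,I\lambda)$. The average of $u(I\xi)$ is $\langle[u],I\lambda\rangle$, which is the same number. Therefore,
\[
\int_{\hat X_y}|\xi|_\omega^2\,d\mu_y=\int_{\hat X_y}u(I\xi)\,d\mu_y\leq M\,\mu_y(\hat X_y)^{1/2}\Big(\int_{\hat X_y}|\xi|^2_\omega\,d\mu_y\Big)^{1/2}.
\]
By Fubini's theorem, $\int|\xi|_\omega^2\,d\mu\leq M^2\mu(X_U)<\infty$.

The form $\omega$ dominates the pull-back of a K\"ahler form on $X$. So $\xi$ is locally square integrable on the smooth locus of $X_U$. Thus, it extends there, and then to $X_U$ by normality. It is complete, since it is vertical and $f$ is proper. Its flow preserves $s$ over $Y'$, hence everywhere, and so it preserves $\Delta$.
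\end{proof}

The exponential map $\VV_\Q\to A_{\rm tors}$ induces a homomorphism $H^1(Y',\VV_\Q)\to H^1(K,A)$.

\begin{proposition}\label{twist}
Let $u\in H^1(Y,R^1\hat f_*\Q)$. There is a locally trivial deformation $(X_t,\Delta_t)\to Y$ of $(X,\Delta)=(X_0,\Delta_0)$, with $t\in\CC$, such that $(X_1,\Delta_1)\in\MM$. The generic fiber of $X_1$ is the twist of $X_\eta$ by the image of $\psi^{-1}(u|_{Y'})$ in $H^1(K,A)$.
\end{proposition}

\begin{proof}
Represent $u$ by a \v Cech cocycle $(u_{ij})$ on a finite open cover $(U_i)$, and set $\lambda_{ij}=\psi^{-1}u_{ij}$. The vector fields of Proposition \ref{fields} commute, since they do over $Y'$. So the maps $\exp(t\xi_{\lambda_{ij}})$ form a cocycle, and we use them to glue the spaces $X_{U_i}\times\CC$. The result is a locally trivial deformation over $Y$, in which $K_{X_t}+\Delta_t$ remains the pull-back of $L$.

We show that $X_1$ is projective. After shrinking the cover, compactness gives an integer $N$ such that all $N\lambda_{ij}$ lie in $H_1(A_y,\Z)$. Let $\mathcal G$ be the sheaf on $Y$ of those automorphisms $\exp(\xi_\lambda)$ from Proposition \ref{fields} whose order divides $N$. Let $\cL$ be an ample line bundle on $X$. It suffices to linearize a power of $\cL$ with respect to $\mathcal G$, as this power then glues to a relatively ample line bundle on $X_1$.

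Let $g$ be a local section of $\mathcal G$. It is isotopic to the identity. Hence, locally over $Y$, the bundle $\cN=g^*\cL\otimes\cL^{-1}$ is the exponential of a section of $R^1f_*\cO_X$. This sheaf is torsion free, and $g$ acts trivially on it over $Y'$. Thus, locally over $Y$, we have $g^*\cN\cong\cN$. Then $g^N=1$ gives $\cN^N\cong\cO$, so $g$ lifts locally to an automorphism $\tilde g$ of $\cL^N$. The power $\tilde g^N$ is a unit of $\cO_Y$, which we may rescale to be $1$.

The commutator of two lifts is also a unit of $\cO_Y$. It is central and multiplicative in each argument, so its $N$-th power is $1$. Hence,
\[
(\tilde g\tilde h)^{2N}=\tilde g^{2N}\tilde h^{2N}[\tilde h,\tilde g]^{N(2N-1)}=\tilde g^{2N}\tilde h^{2N}.
\]
So the lifts with $\tilde g^{2N}=1$ form a sheaf of groups, which is an extension of $\mathcal G$ by the $2N$-th roots of unity. It acts on $\cL^{2N^2}$ through $\mathcal G$, as required.

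Over $Y'$, the cocycle at $t=1$ takes values in $A[N]$. It defines a finite \'etale torsor $P\to Y'$ and a holomorphic isomorphism $X_1\times_YP\cong X\times_YP$, with descent datum given by the action of $A[N]$. This isomorphism respects the boundaries and the polarizations of the fibers. The polarized fibers have finite automorphism groups, so the scheme of such isomorphisms is finite over $P$ after shrinking $Y'$. Hence, its holomorphic sections are algebraic. This identifies the generic fiber, up to a sign that we absorb in $t$.
\end{proof}

\begin{lemma}\label{list}
For a tame set, there is a finite list of triples, each consisting of a finitely presented group, finitely many conjugacy classes in it, and an integral representation, with the following property. For every member, there is a reduced divisor $D\subset Y$ such that $Y^\circ=Y\setminus D$ is smooth, $\VV$ extends to $Y^\circ$, and the triple formed by $\pi_1(Y^\circ)$, the meridians of the components of $D$, and $\VV$ is in the list.
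\end{lemma}

\begin{proof}
By Zarhin's trick \cite{Zar}, $(J\times J^\vee)^4$ has a principal polarization. It defines a rational map $\varphi$ from $Y$ to the coarse moduli space $\mathsf A$ of principally polarized abelian varieties of that dimension. By \S\ref{cbf}, the map $\varphi|_C$ has bounded degree with respect to the Satake compactification. By the Khovanskii--Teissier inequalities, so does the graph of $\varphi$. Thus, the data $(Y,\Supp B_Y,\varphi)$ are parametrized by a scheme of finite type.

Let $\mathsf A(3)\to\mathsf A$ be the cover of level $3$. By Noetherian induction, we may choose $D\supset\Supp B_Y$ in families so that $Y^\circ$ is smooth, $\varphi\colon Y^\circ\to\mathsf A$ is a morphism, and $Y^\sharp=(Y^\circ\times_{\mathsf A}\mathsf A(3))_{\rm red}$ is \'etale over $Y^\circ$. By \cite{Ver}, there are finitely many possibilities for the following data: $\pi=\pi_1(Y^\circ)$, the meridians, and the subgroups of $\pi$ given by the components of $Y^\sharp$, together with their maps to $\pi_1(\mathsf A(3))$.

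Next, we show that $\VV$ has trivial monodromy around each prime divisor $P$ of $Y^\circ$. We work \'etale locally at the generic point of $P$. As $\varphi(P)\subset\mathsf A$, the variety $J$ acquires good reduction $\mathcal J$ over a cyclic cover $Y_1\to Y$ that is totally ramified along $P$. As $P\not\subset\Supp B_Y$, the pair $(X,\Delta+f^*P)$ is log canonical. So $f^*P$ is reduced, $f$ has a section, and the base change of $(X,\Delta)$ to $Y_1$ is klt. The Albanese map $X\times_YY_1\dashrightarrow\mathcal J$ normalized by the section is Galois equivariant. It is a morphism by \cite{HM}, since the fibers of $\mathcal J$ contain no rational curves, and it is surjective. The Galois group acts trivially on the fiber of the source over $P$. Hence, it acts trivially on that of $\mathcal J$, and therefore on the torsion points of $J$. So $\VV$ extends to $Y^\circ$.

The kernel $\pi_3\subset\pi$ of the action on $\VV/3\VV$ has bounded index, and the corresponding cover maps to $Y^\sharp$. So there are finitely many possibilities for $\pi_3$ and for its representation on $(\VV\oplus\VV^\vee)^4$. The semisimple representation $\VV_\Q$ of $\pi$ embeds in the one induced from it, so it lies in a finite list. By the Jordan--Zassenhaus theorem, so does $\VV$.
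\end{proof}

\begin{theorem}\label{albanese}
For a tame set, there is an integer $m$ with the following property. Every member has a locally trivial deformation $(X_1,\Delta_1)\in\MM$ whose Albanese order divides $m$, and whose generic fiber is a twist of $X_\eta$ by an element of $H^1(K,A)$.
\end{theorem}

\begin{proof}
By Kummer theory, $[J^1]$ lifts to a class $\tau\in H^1(K,J_{\rm tors})$. We regard it as an element of $H^1(Y',\VV_\Q/\VV)$.

\step{1}{In this step we make $\tau$ unramified by taking a bounded multiple.}
Let $P$ be a prime divisor on $Y$, and let $K_P$ be the fraction field of the strict henselization at $P$. By Lemma \ref{base}, a component of $f^*P$ that dominates $P$ has multiplicity at most $1/\epsilon$. So $X_\eta$ has a point of degree at most $1/\epsilon$ over $K_P$, and $m_0=\lfloor1/\epsilon\rfloor!$ kills $[J^1]$ over $K_P$.

The group $J(K_P)$ has a divisible subgroup of finite index, given by the identity component of the N\'eron model. So $J(K_P)\otimes\Q/\Z=0$, and $H^1(K_P,J_{\rm tors})\to H^1(K_P,J)$ is injective. Thus, $m_0\tau$ restricts to zero on the meridian of every $P$. In the notation of Lemma \ref{list}, it therefore comes from a class in $H^1(\pi_1(Y^\circ),\VV_\Q/\VV)$ that restricts to zero on the meridians $\gamma_i$ of $D$.

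\step{2}{In this step we lift a bounded multiple of $\tau$ to a rational class.}
A class of this kind is given by the values of a cocycle $z$ on generators, together with elements $v_i$ such that $z(\gamma_i)=(\gamma_i-1)v_i$. These form a solution over $\Q/\Z$ of a finite system of homogeneous linear equations with integer coefficients. By Lemma \ref{list}, only finitely many systems occur. By the Smith normal form, a fixed multiple of any solution lifts to a solution over $\Q$. Hence, for a fixed $m$, the class $m\tau$ is the image of some $c\in H^1(Y^\circ,\VV_\Q)$ that restricts to zero on each $\gamma_i$.

\step{3}{In this step we extend the transcendental part of $c$ over $Y$.}
Let $Y^\flat$ be the complement of the singular loci of $Y$ and $D$, with inclusion $j\colon Y^\circ\to Y^\flat$. Then $c\in H^1(Y^\flat,j_*\VV_\Q)$. This group is $IH^1(Y,\VV_\Q)$, because $Y\setminus Y^\flat$ has codimension at least $2$. By the decomposition theorem \cite{BBD}, the intersection complex of $R^1\hat f_*\Q|_{Y'}$, placed so as to start in degree $1$, is a direct summand of $R\hat f_*\Q$. So there is a class $\gamma\in H^2(\hat X,\Q)$ that vanishes on $\hat F$ and whose Leray class in $H^1(Y',R^1\hat f_*\Q)$ is $\psi(c)$.

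Split the kernel of $H^2(\hat X,\Q)\to H^2(\hat F,\Q)$ into its Hodge classes and a complementary Hodge substructure. Accordingly, write $\gamma=\gamma_{\rm alg}+\gamma_{\rm tr}$ and $c|_{Y'}=c_{\rm alg}+c_{\rm tr}$. By Lemma \ref{transcendental}, the class $\gamma_{\rm tr}$ vanishes in $H^0(Y,R^2\hat f_*\Q)$. So it has a Leray class $u\in H^1(Y,R^1\hat f_*\Q)$ over all of $Y$, and $u|_{Y'}=\psi(c_{\rm tr})$.

A multiple of $\gamma_{\rm alg}$ is the class of a line bundle that defines a point of $J^\vee(K)$. Up to sign, its Leray class is the coboundary of this point in the exponential sequence of $J^\vee$. Hence, $c_{\rm alg}$ is a rational multiple of the coboundary of a point of $J(K)$. Every such multiple reduces to a Kummer class modulo $\VV$. In particular, $c_{\rm alg}/m$ maps to zero in $H^1(K,J)$.

Now apply Proposition \ref{twist} to $-u/m$. The class of the new Albanese torsor is the image of $\tau-c_{\rm tr}/m$, which equals the image of $\tau-c/m$. It is killed by $m$.
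\end{proof}

\section{Fibers with an invariant polarization}

\begin{theorem}\label{polarized}
Fix $w$ and $m$. The pairs in $\MM$ that have an invariant big class of volume at most $w$, and whose Albanese order divides $m$, are bounded in codimension one.
\end{theorem}

\begin{proof}
Let $\alpha$ be the invariant class. Let $e$ be the order of the kernel of $\Pic^\tau(F)\to\Pic^0(A)$, which is bounded by Lemma \ref{fibers}. For a geometric point $x$ of $X_\eta$, let $o_x\colon A\to X_\eta$ be the orbit map. Consider the line bundles $\cN$ of class $\alpha$ on the geometric generic fiber such that $o_x^*\cN$ is symmetric. Twisting $\cN$ by $\nu\in\Pic^\tau$ changes $[-1]^*o_x^*\cN\otimes o_x^*\cN^{-1}\in\Pic^0(A)$ by $o_x^*\nu^{-2}$. So such bundles exist, and they form a torsor under a finite group killed by $2e$.

Therefore, $x\mapsto\cN^{2e}$ is a well-defined $K$-morphism from $X_\eta$ to its Picard scheme. It lands in a geometrically connected component $Q$, which is a torsor under $J^\vee$. This morphism factors through $J^1$. So $[Q]$ is the image of $[J^1]$ under a homomorphism, and $m[Q]=0$. In other words, there is a line bundle of class $2em\alpha$ whose isomorphism class is Galois invariant.

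By Lemma \ref{fibers}, a bounded power of this bundle has a space of sections of bounded dimension $h>0$. Its obstruction to descent in the Brauer group of $K$ is the class of a Severi--Brauer variety of dimension $h-1$, so it is killed by $h$. We obtain a big Cartier divisor of bounded volume on $X_\eta$.

Let $N$ be the closure of this divisor on a small $\Q$-factorialization of $X$. By \cite{BCHM}, it has an ample model over $Y$, which is a crepant birational contraction of $(X,\Delta)$. These ample models are bounded in codimension one by Theorem \ref{JJZ}. We conclude by Lemma \ref{families}(2).
\end{proof}

\section{Splitting off the invariant $2$-forms}\label{secsplit}

In this section, $(X,\Delta)\in\MM$ has smooth general fiber and $\Delta_F=0$. By \cite{Bea}, a characteristic subgroup of finite index in $\pi_1(F)$ gives a cover
\[
\tilde F=A_0\times\prod S_i\times\prod Z_j.
\]
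Here, $A_0$ is an abelian variety, the $S_i$ are irreducible symplectic, and the $Z_j$ are strict Calabi--Yau of dimension at least $3$.

Set $\Pi=\pi_1(X')$ and $V=H_1(A_0,\Z)$. The family $X'\times_{Y'}X'\to X'$ has the diagonal section, so the covers $\tilde F$ form a smooth projective family with a section over $X'$. Thus, $\Pi$ acts on $V$ and on
\[
H^2(\tilde F,\Z)=\textstyle\bigwedge^2V^\vee\oplus\bigoplus H^2(S_i,\Z)\oplus\bigoplus H^2(Z_j,\Z),
\]
permuting the summands of each kind. The $\Pi$-invariant rational classes are the pull-backs of the monodromy invariant classes on $F$.

Let $S$ be the product of those $S_i$ on which some invariant $2$-form is non-zero. It has a $\Pi$-invariant symplectic form. By the local Torelli theorem, the factors $S$ form a locally trivial family over $X'$. Since $\Aut(S)$ is discrete, this family is given by a homomorphism $\rho\colon\Pi\to\Aut(S)$. The image of $\rho$ fixes an ample class, so it is finite.

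For an invariant form $\beta\in H^{2,0}(A_0)$, let $U_\beta\subset H^{1,0}(A_0)$ be the image of $\beta\colon V_\CC\to V_\CC^\vee$. This local system is everywhere of type $(1,0)$, so it is unitary. It also has a flat symplectic form, induced by $\beta$. Write $V_\Q=V_1\oplus V_2$, where $V_1$ is the smallest sum of rational isotypic components with all $U_\beta\subset V^\vee_{1,\CC}$. This is a decomposition of variations of Hodge structure. It is orthogonal for every invariant alternating form, and all such forms on $V_2$ have type $(1,1)$. Every irreducible constituent of $V^\vee_{1,\CC}$ is Galois conjugate to a constituent of some $U_\beta$. Hence:
\begin{equation}\label{faithful}
\text{an element of $\Pi$ that acts trivially on all $U_\beta$ acts trivially on $V_1$.}
\end{equation}

\begin{theorem}\label{splitting}
There are a normal projective variety $W$, an abelian scheme $\cA\to W$ whose rational first homology is the variation $V_1$, and a finite Galois cover
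\[
S\times\cA\longrightarrow X
\]
that is \'etale in codimension one. The pull-back of $\Delta$ and the morphism to $Y$ come from $W$. The Galois group $G$ acts diagonally: on $S$ through $\rho$, and on $\cA\to W$ by affine maps with torsion translation parts.
\end{theorem}

\begin{proof}
\step{1}{In this step we construct the cover over $Y'$.}
Let $X_1'\to X'$ be the Galois cover that kills $\rho$ and the action on $(V\cap V_1)/3$. Let $X_1'\to Y_1'\to Y'$ be the Stein factorization, and let $F_1$ be a fiber of the first map. The finite group of deck transformations of $\tilde F\to F_1$ acts trivially on $S$ and on $V_1$. So $F_1=S\times F_2$, and $V_1$ is a sum of isotypic components of $H_1(F_1,\Q)$.

The section of the family of covers gives a morphism $X_1'\to S$, which restricts to the first projection on each fiber. The second projection is determined by the first, since every map from $S$ to the abelian variety $\Aut^0(F_2)$ is constant. Hence, $X_1'$ is the product of $S$ with a family over $Y_1'$, and the Galois group acts diagonally.

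Let $A_1\subset\Aut^0(X_1'/Y_1')$ be the abelian subscheme corresponding to $V_1$. Choose a Galois invariant multisection that is finite \'etale over $Y_1'$. Summing the differences with its points maps $X_1'$ to the relative Albanese variety. We compose this with a multiple of the projection onto $V_1$. The result is a Galois equivariant morphism $\phi\colon X_1'\to A_1$ with
\[
\phi(e\cdot x)=Ne+\phi(x)\qquad\text{for }e\in A_1,
\]
and we may assume that $3\mid N$. The \'etale cover $\{(x,b)\mid Nb=\phi(x)\}$ of $X_1'$ is isomorphic to $A_1\times_{Y_1'}\phi^{-1}(0)$, by $(x,b)\mapsto(b,(-b)\cdot x)$. Note that $\phi$ is constant along $S$.

Pull this cover back to the cover of $Y_1'$ that trivializes $A_1[N]$, and let $\tilde X'$ be a connected component. Then
\[
\tilde X'=S\times(A_1\times_{Y_1'}W')
\]
for a smooth variety $W'$. By equivariance, $\tilde X'$ is Galois over $X'$. Its group $G$ acts diagonally, on $S$ through $\rho$, and on the second factor by affine maps with translation parts in $A_1[N]$. By construction, an element of $G$ is determined by its actions on $S$, on $(V\cap V_1)/3$ and on $A_1[N]$, together with its translation part.

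\step{2}{In this step we show that the normalization $\tilde X$ of $X$ in $\tilde X'$ is \'etale over $X$ in codimension one.}
Let $\bar W$ be a smooth projective $G$-equivariant compactification of $W'$ that maps to $Y$, with simple normal crossing boundary $\Sigma$. The local monodromies of $V_1$ around $\Sigma$ are quasi-unipotent, and they are unitary on each $U_\beta$. By \eqref{faithful}, they have finite order. As they are trivial on $A_1[N]$, they are trivial. So $A_1$ extends to an abelian scheme $\bar\cA\to\bar W$, and $G$ acts on
\[
p\colon P=S\times\bar\cA\longrightarrow\bar W.
\]
Since $K_X+\Delta\sim_\Q f^*L$, it has a crepant pull-back $K_P+\Delta_P$. The divisor $\Delta_P$ is supported over $\Sigma$. So $\Delta_P=p^*\Delta_{\bar W}$, where $(\bar W,\Delta_{\bar W})$ is log smooth and sub-klt.

Suppose that a prime divisor $E\subset\tilde X$ has inertia group $\langle g\rangle$ of order $m>1$. As $\Delta\geq0$, the ramification formula gives
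\begin{equation}\label{upper}
a(E;P,\Delta_P)\leq m.
\end{equation}
The center of $E$ on $P$ lies over $\Sigma$ and is fixed pointwise by $g$. Let $z$ be a general point of it. By the last sentence of Step 1, $g$ acts non-trivially on the fiber $S\times\bar\cA_{p(z)}$. Since $g$ fixes $z$, it acts non-trivially on $S$ or on $V_1$. In the first case, it acts non-trivially on the cotangent space of $S$ at the image of $z$. In the second, it acts non-trivially on some $U_\beta$, by \eqref{faithful}. Both spaces have a $g$-invariant symplectic form.

Hence, the cotangent space of the fiber at $z$ contains two independent eigenvectors with eigenvalues $\zeta$ and $\zeta^{-1}$, where $\zeta\neq1$. Lift them to eigenfunctions $x,y$ on $P$ near $z$. Both vanish on the center of $E$, and $xy$ is $g$-invariant. Therefore, $\operatorname{ord}_E(xy)$ is a positive multiple of $m$. For small $\delta>0$, the sub-pair $(P,\Delta_P+\delta p^*\Sigma+\operatorname{div}(xy))$ is log smooth and sub-log canonical near $z$. Thus,
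\[
a(E;P,\Delta_P)\geq\operatorname{ord}_E(xy)+\delta\operatorname{ord}_E(p^*\Sigma)>m,
\]
which contradicts \eqref{upper}.

\step{3}{In this step we identify $\tilde X$.}
By Step 2, the pull-back $(\tilde X,\tilde\Delta)$ is a klt pair with effective boundary. After blowing up $\bar W$ over $\Sigma$, we may assume that the components of $\Delta_{\bar W}$ with positive coefficient are disjoint. Then every exceptional divisor over $(P,\Delta_P)$ has log discrepancy greater than $1$. So $P\dashrightarrow\tilde X$ is a birational contraction, and it is given by a complete linear system on $P$. As $H^1(S,\cO_S)=0$, its line bundle is an exterior product, and the map is a product of two maps. The first one embeds $S$. Hence, $\tilde X=S\times X_2$, where $X_2$ underlies a klt pair and $\bar\cA\dashrightarrow X_2$ is a birational contraction.

Let $\mathcal U\to\mathcal M$ be the universal polarized abelian scheme of level $N$ from which $\bar\cA$ is pulled back. The image of $\bar\cA$ in $\mathcal U$ is projective and contains no rational curves. By \cite{HM}, the induced map $q\colon X_2\to\mathcal U$ is a morphism.

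Local sections of $\operatorname{Lie}(\mathcal U/\mathcal M)$ give vector fields on $\bar\cA$. Every prime divisor of $X_2$ appears on $\bar\cA$, so these vector fields are regular on $X_2$. They commute, and they are vertical for the proper map $X_2\to\mathcal M$. So they integrate to an action of $\operatorname{Lie}(\mathcal U/\mathcal M)$ on $X_2$. This action factors through $\mathcal U$ and makes $q$ equivariant, since both statements hold on a dense open set.

Let $W$ be the preimage of the zero section under $q$. Then $x\mapsto(q(x),(-q(x))\cdot x)$ is an isomorphism from $X_2$ to $\cA=\mathcal U\times_{\mathcal M}W$. In particular, $W$ is normal. The boundary comes from $W$ because $\Delta_P=p^*\Delta_{\bar W}$. The remaining claims hold over $W'$, and they extend by continuity.
\end{proof}

\begin{lemma}\label{quotient}
Let $(X,\Delta)\in\MM$ be the quotient of a variety $P$ by a finite group $G$ acting freely in codimension one. Let $P\to W$ be a $G$-equivariant contraction such that the pull-back of $\Delta$ and the morphism to $Y$ come from $W$. Let $\mathcal P\to W\times T$ be a proper $G$-equivariant deformation of $P\to W$ over a connected manifold $T$. Assume that, locally on $\mathcal P$, it is the projection from a product. Then $\mathcal P/G$ is a locally trivial deformation of $(X,\Delta)$.

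Assume moreover that $P_t$ is projective, and that $\omega_{P_t/W}$ and $\omega_{P/W}$ are pull-backs of the same line bundle on $W$. Then $P_t/G$, with its boundary, lies in $\MM$.
\end{lemma}

\begin{proof}
Near any point of $\mathcal P$, the coordinate vector fields of $T$ lift to vector fields that kill the functions from $W$. Average them over the stabilizer of the point. Their flows give an equivariant local trivialization over $W$, which descends to the quotient. For the second claim, the log canonical divisor of $P_t$ is $\Q$-linearly equivalent to the pull-back of $L$. The same then holds on the quotient.
\end{proof}

\section{Fibers without a polarization}

In this section, we consider the pairs that satisfy condition (2) of Theorem \ref{general}. They form a tame set. Fix a characteristic cover of $F_0$ that splits as a product, and let $\tilde F$ be the corresponding cover of $F$. It splits too, with factors deformation equivalent to the given ones. Indeed, small deformations of such a product are products, and a deck transformation that is trivial on a simply connected factor remains so in a connected family.

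We use the notation of \S\ref{secsplit}. Let $\Pi_i\subset\Pi$ be the stabilizer of $S_i$, and set
\[
\Lambda_0=(\textstyle\bigwedge^2V^\vee)^\Pi,\qquad\Lambda_i=H^2(S_i,\Z)^{\Pi_i}.
\]
We equip $\Lambda_i$ with the Beauville--Bogomolov form $q$. It is non-degenerate there, and $\Lambda_i$ contains an ample class.

\begin{proposition}\label{lattices}
The pairs $(V,\Lambda_0)$ form finitely many isomorphism classes. The lattices $\Lambda_i$ form finitely many isometry classes.
\end{proposition}

\begin{proof}
Let $\Pi_3\subset\Pi$ be the kernel of the action on $H^1(\tilde F,\Z)\oplus H^2(\tilde F,\Z)$ modulo $3$. It has bounded index, and it acts through a torsion free group. As $\pi_1(F)$ acts through a finite group, the variations $V$ and $H^2(S_i,\Z)$ descend to an \'etale cover of $Y'$ of bounded degree, with monodromy given by $\Pi_3$. By the Lefschetz theorem, the monodromy group does not change on restriction to the preimage $C_3$ of $C$. By \S\ref{cbf}, their Hodge degrees on $C_3$ are bounded.

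\step{1}{In this step we treat the abelian factor.}
Let $\Gamma_3\subset\Gamma\subset\GL(V)$ be the images of $\Pi_3$ and $\Pi$. Zarhin's trick gives a map of bounded degree from $C_3$ to a moduli space of principally polarized abelian varieties of level $3$. By Lemma \ref{curves}, there are finitely many possibilities for $\Gamma_3$ with its representation $(V\oplus V^\vee)^4$. By semisimplicity and the Jordan--Zassenhaus theorem, the same holds for $(V,\Gamma_3)$. We may thus fix this pair.

Let $\mathbf G$ be the Zariski closure of $\Gamma_3$, and let $\mathbf N$ be its normalizer in $\GL(V_\Q)$. The image of $\mathbf N(\Z)$ in $\mathbf N/\mathbf G$ is arithmetic, so it has finitely many conjugacy classes of finite subgroups \cite[Theorems 4.1 and 4.3]{PR}. The image of $\Gamma$ is one of these subgroups, and it determines $\Lambda_0$.

\step{2}{In this step we treat the symplectic factors.}
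It suffices to bound the discriminant of $\Lambda_i$. Set $\mathsf H=H^2(S_i,\Z)$ and $\mathsf N=\mathsf H^{\Pi_3}$. The lattice $\Lambda_i$ is the invariant lattice of a group of bounded order acting on $\mathsf N$. This order kills $\mathsf N/(\Lambda_i\oplus\Lambda_i^\perp)$, so it suffices to bound the discriminant of $\mathsf N$.

If the period map is locally constant, then $\Pi_3$ acts through a finite group, and so $\mathsf N=\mathsf H$. Otherwise, $\mathsf N$ has type $(1,1)$, and $\mathsf T=\mathsf N^\perp$ has signature $(2,k)$ for some $k$. It then suffices to bound the discriminant of $\mathsf T$. Note that no subgroup of finite index in $\Pi_3$ fixes a non-zero vector of $\mathsf T$. Indeed, $\Pi_3$ acts on the primitive sublattice of vectors with finite orbit through a finite group that is trivial modulo $3$.

Double the form, so that $\mathsf H$ is even. A subgroup of bounded index in $\Pi_3$ acts trivially on $\mathsf H^\vee/\mathsf H$. It also acts trivially on $\mathsf T^\vee/\mathsf T$: if $h\in\mathsf H^\vee$ projects to $t\in\mathsf T^\vee$, then $gt-t=gh-h\in\mathsf H\cap\mathsf N^\perp$. By \cite[Corollary 1.12.3]{Nik}, $\mathsf T$ embeds primitively in a fixed even unimodular lattice $\Omega$ of signature $(2,l)$, with $l$ large. The action of our subgroup extends to $\Omega$ by the identity on $\mathsf T^\perp$.

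After passing to a further subgroup of bounded index, we get a period map of bounded degree from a cover of $C_3$ to the locally symmetric variety of $\Omega$ of level $3$. By Lemma \ref{curves}, its monodromy group lies in one of finitely many conjugacy classes. The lattice $\mathsf T$ is the orthogonal complement of the invariants of this group. So it lies in finitely many isometry classes.
\end{proof}

\begin{proposition}\label{rotate}
There is $w$ such that every pair satisfying condition {\rm(2)} of Theorem \ref{general} has a locally trivial deformation in $\MM$ with an invariant big class of volume at most $w$. If the pair has no non-zero invariant $2$-form, no deformation is needed.
\end{proposition}

\begin{proof}
Write $X=(S\times\cA)/G$ as in Theorem \ref{splitting}.

\step{1}{In this step we deform the abelian scheme.}
The non-degenerate forms in $\Lambda_{0,\R}$ have finitely many connected components, each an open cone. Choose an integral point in each component, for each of the finitely many pairs $(V,\Lambda_0)$. Let $\theta\in\Lambda_0$ be a polarization, and let $\theta_0$ be the chosen point in its component.

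Let $\mathbf Z$ be the centralizer of $\Pi$ in $\GL(V_\Q)$. The orbits of $\mathbf Z(\R)^0$ on the non-degenerate invariant forms are open. Indeed, the differential of the orbit map at $\theta$ sends $\frac12\theta^{-1}\beta$ to any given $\beta\in\Lambda_{0,\R}$. So there is $z\in\mathbf Z(\R)^0$ with $z^*\theta_0=\theta$. It preserves $V_1$ and $V_2$.

On $V_2$, the forms $\theta$ and $\theta_0$ are joined by non-degenerate invariant forms, all of type $(1,1)$. So $\theta_0$ is already a polarization of $V_2$.

Let $\mathcal F\subset V_1\otimes\cO_W$ be the Hodge subbundle. Each $z'\in\mathbf Z(\CC)$ gives another $G$-equivariant holomorphic subbundle $z'\mathcal F$. As $W$ is compact, the set of $z'$ for which $z'\mathcal F$ contains no non-zero real vector is open. It contains $\mathbf Z(\R)$. Over its connected component through the identity, we obtain a holomorphic family of bundles of complex tori on $W$. The underlying real torus bundle and the action of $G$ stay the same, and the action remains holomorphic. The Hodge bundles are all isomorphic. The member $\cA_z$ is polarized by $\theta_0$, so it is projective.

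\step{2}{In this step we deform the hyperk\"ahler factor.}
Choose one factor $S_i$ in each $\Pi$-orbit. By Proposition \ref{lattices}, there is $h_i\in\Lambda_i$ with $q(h_i)$ positive and bounded. If $S_i$ is not a factor of $S$, then $\Lambda_i$ has type $(1,1)$. After a change of sign, $h_i$ lies in the positive cone.

If $S_i$ is a factor of $S$, then $\Pi_i$ acts on it through a finite group that fixes the symplectic form $\sigma$ and a K\"ahler class $\omega_i$. This group acts on the fibers of the twistor family of $\omega_i$. The orthogonal projection of $h_i$ to $\langle\omega_i,\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle$ is non-zero, so it is a K\"ahler class on one of these fibers. On that fiber, $h_i$ has type $(1,1)$ and lies in the positive cone. The fiber is projective by \cite{Huy}. We transport this deformation to the other factors in the orbit by $G$. This gives a $G$-equivariant deformation of $S$ to a projective manifold $S_t$.

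\step{3}{In this step we build the invariant class.}
By Lemma \ref{quotient}, $(S_t\times\cA_z)/G$ gives a locally trivial deformation of $(X,\Delta)$ that lies in $\MM$. We replace $X$ with it. This does not change the monodromy, the variation $V_2$, or the factors of $\tilde F$ other than $A_0$ and $S$. If there is no invariant $2$-form, then $S$ is a point and $V_1=0$, so nothing has moved.

The reflections in prime exceptional divisors of $S_i$ are integral. The closed movable cone is a fundamental domain for the group that they generate, acting on the positive cone \cite[\S 6]{Mar}. Replace $h_i$ with the unique point of its orbit in this domain. It is still $\Pi_i$-invariant, since $\Pi_i$ normalizes the group and preserves the domain. Its volume is now its top self-intersection \cite[\S 4]{Bou}, which is bounded by the Fujiki relation.

Add up $\theta_0$, the distinct $\Pi$-translates of the $h_i$, and the ample generators of the groups $H^2(Z_j,\Z)$. The degrees of the latter are deformation invariants. The sum is a $\Pi$-invariant big class of bounded volume on $\tilde F$. Its norm to $F$ is the required class.
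\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Proposition \ref{rotate}, we may assume condition (1). Then the set is tame by Lemma \ref{fibers}. By Theorem \ref{albanese}, we may deform each pair to one of bounded Albanese order, keeping the invariant class. Now Theorem \ref{polarized} applies.

The fundamental group is a birational invariant of projective klt pairs \cite{Tak}, so it has finitely many possibilities. The stringy $E$-function is a crepant birational invariant \cite{Bat}, and it takes finitely many values on a bounded set. For a smooth projective variety, it determines the Betti numbers.
\end{proof}

\section{Minimal models with $\kappa\geq n-2$}

We first explain how to pass from boundedness in codimension one to boundedness. The use of the cone conjecture for this purpose follows \cite{FHS}. Here, we also have to allow the Picard number of the total space to jump in families.

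\begin{proposition}\label{models}
Let $\mathfrak B\subset\MM$ be a bounded set with $1\leq n-\kappa\leq2$. Assume that each member has no non-zero invariant $2$-form, or has generic fiber of Picard number one. Then the projective klt pairs obtained from members of $\mathfrak B$ by crepant birational contractions over the base are bounded.
\end{proposition}

\begin{proof}
Take a family $(\cX,\mathcal B)\to\cY\to T$ as in Lemma \ref{families}, with $T$ irreducible. By Noetherian induction, we may shrink $T$ and replace it with \'etale covers. Fix a simultaneous resolution $\hat\cX$. Let $\cX_t\dashrightarrow X$ be a contraction as in the statement. Let $H$ be a $\Q$-divisor on $X$ that is ample over $\cY_t$, and let $\hat H$ be its pull-back to $\hat\cX_t$, computed on a common resolution. The induced map of general fibers over $\cY_t$ is a morphism, since they have dimension at most $2$. No shrinking of $T$ below depends on $t$ or on $X$.

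\step{1}{In this step we choose $H$ so that it extends to the family.}
Let $\HH$ be the variation on $T$ with fibers $H^2(\hat\cX_t,\Q)$. Write $\HH=\HH_{\rm alg}\oplus\HH_{\rm tr}$, where $\HH_{\rm alg}$ consists of the Hodge classes at a very general point. We may assume that $\HH_{\rm alg}$ is spanned by finitely many divisors on $\hat\cX$. We may also assume that the classes vanishing on the general fibers of $\hat\cX_t\to\cY_t$ form a subvariation $\HH_0$. It is the sum of its intersections with the two summands.

By Lemma \ref{transcendental}, for very general $t$, the classes in $\HH_{\rm tr}\cap\HH_0$ vanish on all fibers of $\hat\cX_t\to\cY_t$. After shrinking $T$, the restriction maps
\[
H^2(\hat\cX_t,\Q)\to H^0(\cY_t,R^2\hat f_{t*}\Q)
\]
form a morphism of local systems, by constructibility and proper base change. So the vanishing holds for all $t$.

We claim that $[\hat H]\in\HH_{\rm alg}+\HH_0$. If $\cX_t$ has no invariant $2$-form, then $\HH/\HH_0$ has type $(1,1)$, and so $\HH_{\rm tr}\subset\HH_0$. If its generic fiber has Picard number one, then on that fiber $\hat H$ is numerically proportional to the pull-back of a polarization of $\cX$. The claim follows in both cases.

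Thus, there is a $\Q$-divisor $\hat{\mathcal H}$ in the span of the chosen divisors such that $\hat H-\hat{\mathcal H}_t$ is numerically trivial over $\cY_t$. As $X$ has rational singularities, this difference descends to a $\Q$-Cartier divisor on $X$ \cite[12.1.4]{KM}. After subtracting it from $H$, we have $\hat H=\hat{\mathcal H}_t$.

\step{2}{In this step we fix a finite list of models.}
Replace $\cX$ with a small $\Q$-factorialization. By Theorem \ref{MS}, the targets $\mathcal Z$ of its birational contractions over $\cY$ form a finite list, up to isomorphism over $\cY$. By \cite{BCHM}, each $\mathcal Z$ receives finitely many crepant projective birational morphisms from pairs with effective boundary. Shrink $T$ so that each of these morphisms restricts to a birational morphism of normal varieties over every $t$. We also require the exceptional locus and its image to keep their codimensions on each fiber.

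\step{3}{In this step we find $X$ in the list.}
Let $\mathcal H$ be the push-forward of $\hat{\mathcal H}$ to $\cX$. We may assume that push-forward commutes with restriction to fibers for the divisors chosen in Step 1. Then $\mathcal H_t$ is the pull-back of $H$. As $\cX_t\dashrightarrow X$ is a birational contraction, $X$ is the relative $\operatorname{Proj}$ of the section ring of $\mathcal H_t$ over $\cY_t$.

On a general fiber over $\cY_t$, the divisor $\mathcal H_t$ has positive degree and positive top self-intersection. Since the fibers have dimension at most $2$, it follows that $\mathcal H$ is big over $\cY$. Run an $\mathcal H$-MMP over $\cY$, and pass to the ample model $\mathcal Z$ \cite{BCHM}. Every morphism in this process is isomorphic over $\cY$ to one in the list. So each flip restricts over $t$ to an isomorphism in codimension one. Each divisorial contraction changes the restriction of $\mathcal H$ by an effective exceptional divisor. Hence, the section ring over $\cY_t$ never changes, and $X\cong\mathcal Z_t$, compatibly with the boundaries.
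\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\kappa=n$, this is \cite{MST}. Assume that the fibers have dimension $1$ or $2$. Let $(X^+,\Delta^+)\to(X,\Delta)$ be a crepant model that extracts exactly the divisors of the minimal resolution of $X_\eta$, and let $(F^+,\Delta_F^+)$ be its fiber. The torsion index of $K_F+\Delta_F$ is bounded \cite[Corollary 1.11]{PS}. So, after enlarging $\Phi$, we may assume that the pairs $(X^+,\Delta^+)$ lie in $\MM$.

\step{1}{In this step we show that $(X^+,\Delta^+)$ satisfies one of the conditions in Theorem \ref{general}.}
If $F^+$ is a curve, the class of a point gives (1). If it is a surface and $\Delta_F^+=0$, it is a K3, Enriques, abelian or bielliptic surface. Then (2) holds, for one of finitely many $F_0$.

Otherwise, an MMP over $K$ contracts $X^+_\eta$ to a smooth del Pezzo surface or conic bundle $Q$. The pair $(Q,\Delta_Q)$ is Calabi--Yau and $\epsilon$-log canonical for a fixed $\epsilon$. In the del Pezzo case, the pull-back of $-K_Q$ gives (1). In the conic bundle case, let $\ell$ be the class of a geometric fiber. A geometric curve $\Gamma$ with $K_Q\cdot\Gamma>0$ has $\Gamma^2<0$, and it occurs in $\Delta_Q$ with a coefficient $b\leq1-\epsilon$. From
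\[
-2-\Gamma^2\leq K_Q\cdot\Gamma\leq-b\Gamma^2
\]
we get $K_Q\cdot\Gamma\leq2/\epsilon$. So, for $k=\lceil2/\epsilon\rceil+1$, the invariant class $-K_Q+k\ell$ is nef and big, with volume at most $8+4k$. Its pull-back gives (1).

In particular, the pairs $(X,\Delta)$ form a tame set.

\step{2}{In this step we treat the pairs without invariant $2$-forms.}
Apply Theorem \ref{albanese} to $(X,\Delta)$. This creates no invariant $2$-form, so we may assume that the Albanese order is bounded. By Step 1 and Proposition \ref{rotate}, the pair $(X^+,\Delta^+)$ has an invariant big class of bounded volume. By Theorem \ref{polarized}, it is isomorphic in codimension one to a member of a bounded set. The pair $(X,\Delta)$ is a crepant birational contraction of that member. So it is bounded by Proposition \ref{models}.

\step{3}{In this step we treat the pairs with an invariant $2$-form.}
Now $F^+$ is a K3 surface or an abelian surface. We claim that $X=(F\times W)/G$, where $G$ acts diagonally and freely in codimension one, faithfully on $W$ and symplectically on $F$, and where the boundary comes from $W$.

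In the K3 case, Theorem \ref{splitting} gives $X^+=(F^+\times W^+)/G$. The pull-back to $F^+\times W^+$ of an ample line bundle on $X$ is an exterior product. So the normalization of $X$ in this cover is a product $F\times W$. In the abelian case, $H^{1,0}(F)$ is flat, so the abelian scheme in Theorem \ref{splitting} is constant. We divide it by the kernel of the action of $G$ on $W$. This proves the claim.

Let $\Lambda\subset H^2(F^+,\Z)$ be the lattice of $G$-invariant classes that are orthogonal to the curves contracted by $F^+\to F$. It has signature $(3,k)$ for some $k\geq0$. It is the invariant lattice of the finite group generated by the image of $G$ and the reflections in these curves. This group has bounded order by Minkowski's theorem. So $\Lambda$ has bounded discriminant, and it contains a class $h$ with $h^2$ positive and bounded.

A $G$-invariant K\"ahler class on $F$ contains a hyperk\"ahler orbifold metric \cite{KT}, which is flat in the abelian case. Its twistor family is locally trivial and $G$-equivariant. As in the proof of Proposition \ref{rotate}, the class $h$ has type $(1,1)$ on one of its fibers. By the local Torelli theorem, the locally trivial $G$-equivariant deformations of that fiber fill an open subset of the period domain of $\Lambda$. Choose one, $F_t$, whose period is very general in $h^\perp$. Then the Hodge classes in $\Lambda$ are proportional to $h$.

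As $h^2>0$ and $F_t$ has rational singularities, $F_t$ is projective. A $G$-invariant ample class lies in $\Lambda$, so $h$ or $-h$ is ample. By Lemma \ref{quotient}, we may replace $X$ with $(F_t\times W)/G$. Its generic fiber has Picard number one, and it has an invariant ample class of bounded volume. Both properties are preserved by Theorem \ref{albanese}. We conclude by Theorem \ref{polarized} and Proposition \ref{models}.

The topological statements follow, because locally trivial deformations preserve the homeomorphism type and smoothness.
\end{proof}

\begin{proof}[Proof of Corollary \ref{topology}]
The Kodaira dimension is the largest $\kappa$ for which $c^\kappa$ is not torsion, so $\kappa\geq n-2$. In $H^{2\kappa}(X,\Q)$, we have $c^\kappa=v[F]$, where $v$ is the Iitaka volume and $[F]$ is integral. Hence, $v=a/b$, where $a$ is the divisibility of $c^\kappa$ modulo torsion and $b$ is a positive integer.

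The fibers are smooth of dimension at most $2$. As in the proof of Lemma \ref{base}, the coefficients of $B_Y$ lie in a DCC set, and $\mathbf M$ has bounded b-Cartier index. So the possible values of $v$ satisfy the DCC \cite[Theorem 1.1]{Bir21}. Thus, only finitely many $b$ occur, and Theorem \ref{main} applies.
\end{proof}

\end{document}
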